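\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\tri}{\mathcal{T}}
\newcommand{\neck}{\mathcal{N}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\unc}{\operatorname{unc}}

\begin{document}

\title{\Large Computational topology and minimal triangulations:\\
The complexity of a 3-manifold is NP-hard to approximate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The complexity of a closed 3-manifold is the least number of tetrahedra
needed to triangulate it. This invariant organises the census of
3-manifolds, and practical algorithms begin by trying to approach it.
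Although it has long been regarded as very difficult to compute, no
hardness result appears to be known. Here we prove that computing it is
NP-hard. Moreover, there is a constant $\varepsilon_0>0$ for which even
approximation within a factor of $1+\varepsilon_0$ is NP-hard. This holds
for closed orientable hyperbolic manifolds in a single commensurability
class, and so it applies equally to Matveev's complexity. The proof
assembles manifolds from pieces with two competing triangulations, and uses
hyperbolic volume to show that a minimal triangulation must choose between
them almost everywhere.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Most algorithms in 3-manifold topology take a triangulation as input, and
many run in time exponential in its size. One therefore wants the smallest
triangulation available. For a closed 3-manifold $M$, the least possible
number of tetrahedra is called the \emph{complexity} $c(M)$. Its systematic
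study goes back to Matveev \cite{matveev90}, and it plays the role for
3-manifolds that crossing number plays for knots.

For orientable $M$ the complexity is computable, since one can list all
triangulations in order of size and solve the homeomorphism problem for each
\cite{kuperberg19}. Its value is nevertheless known in few cases:
\begin{itemize}
\item \emph{Exact values} come from computer censuses and from special
infinite families, such as certain lens spaces \cite{hobkirk26,jrt09}. For
cusped manifolds, the analogous invariant is known whenever there is a
decomposition into regular ideal tetrahedra \cite{anisov05,fominykh16}.
\item \emph{Estimates up to a constant factor} are known for further
families, including the L\"obell manifolds \cite{mpv09} and hyperbolic
surface bundles with a fixed fibre \cite{lackenby24}.
\end{itemize}

It is natural to ask whether this difficulty is inherent. NP-hardness is
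known for the genus of a knot in a 3-manifold \cite{aht06}, for Heegaard
genus \cite{bachman17}, and for the crossing number of a link
\cite{demesmay20}. To our knowledge the question has remained open for
$c(M)$. There are two obstacles to a reduction:
\begin{enumerate}[(i)]
\item \emph{The lack of sharp lower bounds.} A reduction must control every
triangulation of the manifolds that it produces, and the general lower bounds
are too coarse to tell a good solution from a bad one.
\item \emph{The lack of additivity.} If a manifold is glued together from
gadgets, then a minimal triangulation need not respect the gadgets.
\end{enumerate}

In this paper we overcome both obstacles. We prove that \emph{it is NP-hard
to approximate $c(M)$ within some constant factor $1+\varepsilon_0$, even for
closed orientable hyperbolic manifolds} (Theorem~\ref{thm:main}). In
particular, deciding whether $c(M)\le n$ is NP-hard.

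Our construction echoes a method of Burton, Paix\~ao and Spreer \cite{bps13},
who were studying the number and size of normal surfaces. In their binomial
triangulations, each building block carries two interchangeable subsurfaces,
one of which adds genus. This gives exponentially many surfaces, with a cost
that is a sum of local terms. They also pass from bounded to closed examples
using a plug that is too small to affect the growth rate. We use none of their
theorems, but our design is loosely analogous, with surfaces in a fixed triangulation
replaced by triangulations of a fixed manifold:
\begin{itemize}
\item Each vertex of a graph $G$ gives a cusped hyperbolic piece with two
triangulations of equal size.
\item Each edge of $G$ gives a collection of necks between two pieces. A neck
costs extra tetrahedra when its two ends make the same choice.
\item The cusps are closed by plugs whose cost is negligible.
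\end{itemize}
The best choices then correspond to a maximum cut in $G$. Most of our work
goes into showing that no other triangulation does appreciably better.

The geometric ingredients have a long history. Our pieces are built from
L\"obell polyhedra using Vesnin's colouring construction \cite{vesnin87}, and
we take their volumes from Matveev, Petronio and Vesnin \cite{mpv09}. The two
triangulations come from the two ways of cutting an ideal cube into five
tetrahedra; the fact that these may fail to match across a manifold is noted
in \cite{fominykh16}. Our rigidity argument is a local form of the
Gromov--Thurston proof of Mostow rigidity \cite{thurston}. Simplices of nearly
maximal volume were applied to complexity by Francaviglia, Frigerio and
Martelli \cite{ffm12}.

The closest earlier hardness results are the following. Below, De Loera and
Richter-Gebert \cite{below04} show that finding a smallest triangulation of a
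convex 3-polytope is NP-hard. There the manifold is a ball, and the difficulty
comes from requiring straight tetrahedra on prescribed vertices. Tillmann and
Tsvietkova \cite{tillmann26} show that it is NP-hard to minimise the number of
bistellar moves and certain edge collapses between two given triangulations of
the 3-sphere. Neither result concerns an invariant of the underlying manifold.

\section{Preliminaries}
\label{sec:prelim}

A \emph{triangulation} $\tri$ consists of $|\tri|$ tetrahedra whose faces are
affinely identified in pairs. It need not be a simplicial complex, and it may
have any number of vertices. For manifolds with boundary we leave some faces
unpaired, and for cusped manifolds we allow ideal vertices. Surfaces and
embeddings are assumed to be tame.

For closed irreducible $M$ other than $S^3$, $\mathbb{RP}^3$ and $L(3,1)$, the
number $c(M)$ equals \emph{Matveev's complexity}, the least number of true
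vertices in an almost simple spine of $M$ \cite{matveev90,matveev03}.

We write $\omega=e^{\pi\sqrt{-1}/3}$ and $\Lambda=\Z[\omega]$, and we view
$\Lambda$ as the vertex set of the equilateral triangulation of $\C$. Let $v_3$
be the volume of a regular ideal tetrahedron in $\Hy$; the inradius of this
tetrahedron is $\frac12\log2$. We use the following standard facts.
\begin{enumerate}[(H1)]
\item A geodesic tetrahedron has volume at most $v_3$, with equality only if
it is regular and ideal. If the volumes of a sequence of tetrahedra tend to
$v_3$, then after applying isometries their vertices converge to those of a
regular ideal tetrahedron, and their incentres converge to its incentre
\cite[\S3]{ffm12}.
\item A triangulation of an oriented finite-volume hyperbolic manifold $M$ can
be \emph{straightened}, by replacing each lifted tetrahedron with the geodesic
tetrahedron on the same vertices. The signed volumes then add up to $\vol M$
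\cite{francaviglia04,thurston}. In particular, the \emph{defect}
$D(\tri)=|\tri|-\vol(M)/v_3$ is non-negative.
\item A regular ideal tetrahedron belongs to exactly one \emph{regular tiling},
that is, a face-to-face tiling of $\Hy$ by such tetrahedra. The tiling that
contains $(0,1,\omega,\infty)$ has orientation-preserving symmetry group
$\mathrm{PGL}_2(\Lambda)$ \cite{maclachlan03}.
\end{enumerate}

Four alternate vertices of a regular ideal cube span a \emph{central}
tetrahedron. Its faces cut the cube into five regular ideal tetrahedra
\cite{fominykh16}. The tiling of $\Hy$ by regular ideal cubes has a bipartite
1-skeleton, and so it can be subdivided in this way into exactly two regular
tilings.

For a graph $G$ with $N$ vertices, let $\unc(G)$ be the least number of edges
$uv$ with $\sigma_u=\sigma_v$, over all maps $\sigma\colon V(G)\to\Z_2$. This
is the number of edges missed by a maximum cut. There is a rational constant
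$\alpha>0$ such that, given a cubic graph $G$ and an integer $b$, it is NP-hard
to distinguish
\begin{equation}\label{eq:gap}
\unc(G)\le b\qquad\text{from}\qquad \unc(G)\ge b+\alpha N
\end{equation}
\cite{berman99}. Joining the components in a chain by bridges does not change
$\unc(G)$. We therefore work with connected graphs of maximum degree at most
four.

\section{Manifolds with competing triangulations}
\label{sec:upper}

Here we build a closed manifold $M_G$ from a graph $G$, and bound its
complexity from above. In this section and the next we give the constructions
and outline the arguments. Complete proofs are in the appendix.

\subsection{Pieces with two states}

In the upper half-space, place a hemisphere of radius $1/\sqrt2$ at each
$a\in\Lambda$, and let $\widetilde P_\infty$ be the region above them all. This
is a right-angled polyhedron, with a hexagonal face for each $a\in\Lambda$ and
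a finite vertex for each triangle of $\Lambda$. We call the part of
$\widetilde P_\infty$ above one triangle a \emph{corner}. Reflecting a corner
in its three hemispheres gives eight corners, which form a regular ideal cube.

For large $m$ we define a second right-angled polyhedron $\widetilde P_m$, with
faces indexed by $\Lambda/m\Z$. The hemisphere for $a=x+y\omega$ has centre
$z_a$ and radius $\sqrt2\,\sin(\pi/m)\,|z_a|$, where
\[
z_a=\exp\Bigl(\frac{(2x+y)\pi\sqrt{-1}}{m}-yh\Bigr),\qquad
\cosh h=\frac{\cos(\pi/m)}{\cos(2\pi/m)},\quad h>0 .
\]
The translations of $\Lambda$ and complex conjugation act isometrically on both
polyhedra. Let $P_\infty$ and $P_m$ be the quotients by $m\Lambda$. The faces
of each are indexed by the vertices of the triangulated torus $L=\C/m\Lambda$.
The space $P_m$ is a solid torus, and deleting its core leaves a space
homeomorphic to $P_\infty$.

List the four vectors of odd weight in $\Z_2^3$ as
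$\lambda_0,\dots,\lambda_3$, and give $a=x+y\omega$ the \emph{colour}
$\lambda(a)=\lambda_{(2x+y)\bmod4}$. The three colours on any triangle form a
basis of $\Z_2^3$. The colouring is invariant under conjugation and under
translation by $2$ and by $\sqrt{-3}$, and hence under $4\Lambda$.

Let $r$ be a positive integer and let $m$ be a multiple of $16r$. Divide $L$
into
\[ q=(m/16r)^2 \]
rhombic \emph{blocks} with sides $16r$ and $16r\omega$, starting from the
origin. In each block, the four vertices at offsets $x+y\omega$ with
$x,y\in\{4r,12r\}$ are called \emph{ports}. At each vertex of $G$, assign
distinct offsets to the incident edges.

Now take a copy $P_{v,g}$ of $P_m$ for each $v\in V(G)$ and $g\in\Z_2^3$, and
glue as follows.
\begin{itemize}
\item For each edge $uv$ of $G$ and each block, let $a$ and $a'$ be the ports
of that block assigned to the edge at $u$ and at $v$. For all $g$, glue face
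$a$ of $P_{u,g}$ to face $a'$ of $P_{v,g}$, using the isometry induced by
$z\mapsto a'+\overline{z-a}$. These eight gluings form a \emph{neck}.
\item Glue every remaining face $a$ of $P_{v,g}$ to face $a$ of
$P_{v,g+\lambda(a)}$ by the identity.
\end{itemize}
Call the result $M_G$. The same gluings applied to $P_\infty$ give a space
$X_G$. We write $L_v$ for the copy of $L$ that lies beneath the eight copies of
$P_\infty$ belonging to $v$.

\begin{lemma}\label{lem:manifold}
For large $m$, the space $M_G$ is a closed connected orientable hyperbolic
manifold, which covers a compact orbifold depending only on $m$. Its volume is
$(10+o(1))\,m^2Nv_3$, where the $o(1)$ term depends only on $m$. The complement
of the $8N$ cores is homeomorphic to $X_G$, which is a hyperbolic manifold
tiled by $2m^2N$ regular ideal cubes.

If some necks are omitted, and their faces are glued by the second rule, then
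we obtain a closed orientable hyperbolic manifold of the same volume, possibly
disconnected.
\end{lemma}

From now on we regard $X_G$ as a subset of $M_G$. Away from the necks there is
one cube above each triangle of $L_v$, with its vertices labelled by
$g\in\Z_2^3$. For $\sigma\in\Z_2$, we put this cube in \emph{state $\sigma$} by
cutting it into five tetrahedra, so that the central one is spanned by the
labels of weight $\sigma$ modulo~$2$. Adjacent cubes in the same state match
along their common faces.

\subsection{The cost of a neck}

A cube in the middle of a neck has four corners from $u$ and four from $v$, and
it has edges joining $(u,g)$ to $(v,g)$. The subdivision into five tetrahedra
therefore extends through a neck when its ends are in \emph{different} states.

To measure what happens otherwise, call the cycle of vertices at graph distance
$i$ from a port its \emph{ring of radius $i$}, where $3\le i\le3r$. The ring
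bounds a hexagon with $6i^2$ triangles. Let $\neck_i$ be the part of $X_G$
above the two hexagons of radius $i$ at a neck, with its sixteen ideal points
added. This is a compact 3-manifold made of $12i^2$ cubes, and it depends only
on $i$.

Triangulate both ends of $\partial\neck_i$ according to state $0$, and let
$\nu_i$ be the least size of a triangulation of $\neck_i$ extending this. Using
state $1$ at both ends gives the same number, by the symmetry
$g\mapsto g+\lambda_0$.

\begin{lemma}\label{lem:neck}
For every $i\ge3$ we have $\nu_i>60i^2$.
\end{lemma}

The reason is that $60i^2$ tetrahedra would all have to straighten to regular
ideal ones, and a single regular tiling would then join the two ends. We may
now define a universal positive integer
\[ w=\min_{i\ge3}\,(\nu_i-60i^2), \]
and fix a radius $i_0$ that attains it. We never need the value of $w$. What
matters is that the same number appears in our upper and lower bounds.

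\subsection{Closing the cusps}

\begin{theorem}\label{thm:upper}
If $r\ge i_0$ and $m$ is large, then
$c(M_G)\le10m^2N+wq\,\unc(G)+24mN$.
\end{theorem}

We choose states according to a maximum cut, and pay $w$ at each neck of each
uncut edge. The last term pays for plugging the cusps. For fixed $r$ it is
negligible beside $qN$, because $q$ grows quadratically in $m$.

\section{Lower bounds and hardness}
\label{sec:lower}

\subsection{Rigidity of small triangulations}

The first step is to see that our pieces have no third state. Let $R_a$ denote
reflection in face $a$ of $\widetilde P_\infty$. The images of the corners
under the group generated by these reflections form a tiling of $\Hy$ by
regular ideal cubes.

\begin{lemma}\label{lem:two}
A regular tiling that is invariant under $R_0R_a$ for all
$a\in\{\pm2,\pm\sqrt{-3}\}$ is one of the two subdivisions of this tiling by
cubes.
\end{lemma}

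This is a short calculation with $2\times2$ matrices. Our colouring was chosen
so that these four isometries correspond to loops in the manifold, and such
loops occur near every cube away from the necks. Combining this with a
compactness argument, we find that a triangulation of small defect contains
large parts of the triangulations from Section~\ref{sec:upper}.

\begin{lemma}\label{lem:rigid}
For every $\varepsilon>0$ there is a constant $C$ such that the following holds
whenever $m\ge C$, for all $r$ and $G$. Let $\tri$ be a triangulation of $M_G$
with $|\tri|\le11m^2N$ and defect $D$. Then the triangles of the tori $L_v$ can
be divided into \emph{clean} and \emph{unclean} ones so that:
\begin{enumerate}[(i)]
\item at most $\varepsilon m^2N+C(D+qN)$ triangles are unclean;
\item at most $C(D+qN)$ edges separate a clean triangle from an unclean one;
\item if $K$ is the interior of the union of the clean triangles, and $X_K$ is
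the part of $X_G$ above $K$, then there is a choice of state on each component
of $K$ and an orientation-preserving embedding $\varphi\colon X_K\to M_G$,
homotopic to the inclusion, that carries the tetrahedra of these states
simplicially to tetrahedra of $\tri$.
\end{enumerate}
\end{lemma}

\subsection{Adding up the necks}

Lemma~\ref{lem:rigid} lets us surround most necks by surfaces made from faces
of $\tri$, but it locates these surfaces only up to homotopy. To identify what
lies between them, define a \emph{truncated neck} to be the part of $\neck_i$
at height at most $1$ in each copy of $P_\infty$. This is a submanifold of
$M_G$ homeomorphic to $\neck_i$. Its boundary consists of truncated faces of
cubes and sixteen horospherical discs, which we call \emph{caps}.

\begin{lemma}\label{lem:isotopy}
Let $r\ge4$. Choose any set of necks, and for each a radius between $r$ and
$2r$. Let $F$ be the union of the boundaries of the corresponding truncated
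necks. Then every embedding $F\to M_G$ homotopic to the inclusion extends to a
homeomorphism of $M_G$ isotopic to the identity.
\end{lemma}

\begin{theorem}\label{thm:estimate}
For every $\eta>0$ there are $r$ and $m$ such that every connected graph $G$
with $N$ vertices and maximum degree at most four satisfies
\[ \bigl|\,c(M_G)-10m^2N-wq\,\unc(G)\,\bigr|\le\eta\,qN . \]
\end{theorem}

For the lower bound, we find inside a minimal triangulation nearly $q\unc(G)$
triangulated necks whose ends are in equal states. We cut these out and plug
the holes with standard pieces, which saves at least $w$ tetrahedra each time.
This changes the manifold but not its volume, and so the total saving is at
most the original defect.

\subsection{The reduction}

\begin{theorem}\label{thm:main}
There is a constant $\varepsilon_0>0$ with the following property. Given a
triangulation of a closed orientable hyperbolic 3-manifold $M$ and an integer
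$n$, it is NP-hard to distinguish $c(M)\le n$ from
$c(M)>(1+\varepsilon_0)n$. This remains true when $M$ is required to cover one
fixed compact hyperbolic orbifold.
\end{theorem}

\begin{proof}
Fix $r$ and $m$ by applying Theorem~\ref{thm:estimate} with $\eta=\alpha/4$.
Fix also a triangulation of $P_m$ that subdivides each hexagonal face
barycentrically. Given an instance $(G,b)$ of \eqref{eq:gap}, where we may
assume $0\le b\le2N$, we glue $8N$ copies of this triangulation to obtain $M_G$
in polynomial time. Put
\[ n=\lfloor10m^2N+wqb+\alpha qN/4\rfloor . \]
If $\unc(G)\le b$ then $c(M_G)\le n$. If $\unc(G)\ge b+\alpha N$ then
$c(M_G)\ge n+\alpha qN/2$, since $w\ge1$. As
$n\le(10m^2+2wq+\alpha q)N$, we may take
$\varepsilon_0=\alpha q/(30m^2+6wq+3\alpha q)$.
\end{proof}

\begin{corollary}
Unless $\mathbf{P}=\mathbf{NP}$, no polynomial-time algorithm converts every
triangulation of a closed 3-manifold $M$ into one with at most
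$(1+\varepsilon_0)c(M)$ tetrahedra. Unless $\mathbf{NP}=\mathbf{coNP}$, true
statements of the form $c(M)>n$ do not all have certificates that can be
verified in polynomial time.
\end{corollary}

Indeed, such an algorithm would solve the problem in Theorem~\ref{thm:main},
and such certificates would place the complement of an NP-hard problem in
$\mathbf{NP}$.

\section{Discussion}
\label{sec:conc}

The geometry of our manifolds is entirely explicit. Their injectivity radii are
bounded below, and their volumes depend only on $N$. Knowing the hyperbolic
structure therefore does not make complexity easy to compute: the difficulty
lies in the small difference between $c(M)$ and $\vol(M)/v_3$.

Our constants are not explicit. The integer $w$ is a minimum over infinitely
many radii, and $r$ and $m$ come from a compactness argument. This does not
affect NP-hardness, since the reduction uses only finitely many fixed
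integers, but we obtain no numerical value for $\varepsilon_0$.

We have not addressed membership in $\mathbf{NP}$, the problem of recognising
whether a given triangulation is minimal, or ideal triangulations of knot
complements. The last two seem to need new ideas. We determine $c(M_G)$ only up
to a small relative error, and our necks make essential use of gluings that
need not be realisable in the 3-sphere.

\appendix
\section*{Appendix: Additional proofs}

Throughout the appendix we write $M=M_G$ and $X=X_G$.

\subsection*{Proof of Lemma~\ref{lem:manifold}}

We begin with the geometry of $\widetilde P_m$. The formula for $h$ gives
$|1-z_a|^2=2\sin^2(\pi/m)(1+|z_a|^2)$ for the six neighbours $a$ of $0$, and so
neighbouring hemispheres are orthogonal. Translation by $a$ acts as
$z\mapsto z_az$, and conjugation acts as $z\mapsto\cos(2\pi/m)/\bar z$.

We have $h\sim\sqrt3\,\pi/m$. Hence, after the change of coordinates
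$z\mapsto m(z-1)/(2\pi\sqrt{-1})$, each hemisphere converges to the
corresponding hemisphere of $\widetilde P_\infty$, and only those with $a$
bounded modulo $m\Z$ meet a given compact set. In this sense
$\widetilde P_m\to\widetilde P_\infty$.

By this convergence and the translational symmetry, for large $m$
non-neighbouring hemispheres are disjoint, and the discs beneath the
hemispheres cover $\C\setminus\{0\}$. Thus $P_m$ is a compact solid torus with
the stated faces. Its core is the image of the geodesic from $0$ to $\infty$,
and a horizontal row of $L$ is a meridian. The planes of reflection
perpendicular to the core cut $P_m$ into $m$ copies of the right-angled L\"obell
polyhedron with two $m$-gons and $2m$ pentagons. Eight such polyhedra have
total volume $(10+o(1))mv_3$ \cite[\S2]{mpv09}, which gives the volume of $M$.

The neck gluings preserve the colours of the faces around a port, and the
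colours at each vertex are independent. Therefore four copies of $P_m$ meet
around each edge and eight around each vertex, and $M$ is a hyperbolic
manifold. Orient $P_{v,g}$ according to the parity of the weight of $g$.
Ordinary gluings change this parity and use the identity, whereas neck gluings
preserve it and use a reflection. So $M$ is oriented. It is connected because
$G$ is connected and the colours span $\Z_2^3$. Only this last step requires
the necks to be present.

Every gluing map extends to a symmetry of $\widetilde P_m$. The lifts of the
$P_{v,g}$ therefore form the tessellation of $\Hy$ obtained by repeatedly
reflecting $\widetilde P_m$ in its faces. The symmetry group of this
tessellation is discrete and contains $\pi_1(M)$, and its quotient is the
required orbifold.

The same checks apply to $X$, whose $16m^2N$ corners fit together in eights to
form regular ideal cubes. Finally, $P_m$ minus its core and $P_\infty$ are both
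products of their boundary with $[0,1)$, using rays perpendicular to the core
and vertical rays respectively. The boundaries have the same hexagonal tiling
with the same symmetries. This gives a homeomorphism compatible with all the
gluings. \qed

\subsection*{Proof of Lemma~\ref{lem:neck}}

Form the cusped manifold from two vertices and a single neck, with $r\ge i$.
Use state $0$ everywhere outside $\neck_i$, and use a triangulation with
$\nu_i$ tetrahedra inside. The tetrahedra outside are already straight. By
(H2), those inside straighten to a total signed volume of $60i^2v_3$.

Suppose $\nu_i\le60i^2$. By (H1), every tetrahedron then straightens to a
positively oriented regular ideal tetrahedron. Adjacent tetrahedra lie on
opposite sides of their common face, and so all their lifts belong to one
regular tiling. However, the two ends of the neck are in equal states, and so
the tetrahedra at the two ends of a lifted neck belong to different
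subdivisions of the tiling by cubes. This contradicts (H3). \qed

\subsection*{Proof of Theorem~\ref{thm:upper}}

Choose $\sigma\colon V(G)\to\Z_2$ attaining $\unc(G)$, and use state $\sigma_v$
above $L_v$. At each neck with equal states, use an optimal triangulation of
$\neck_{i_0}$. This triangulates $X$ with $10m^2N+wq\unc(G)$ tetrahedra. The
dual 2-skeleton is a simple polyhedron with this many true vertices. Its
complement in $M$ consists of $8N$ open solid tori and possibly some open
balls.

The row $y=0$ of $L_v$ avoids the hexagons of all the necks. In the link of
each ideal vertex it gives an embedded meridional edge cycle, of length $m$ or
$2m$ according to the state. These cycles have total length at most $16mN$.
Attach a meridian disc to the polyhedron along each, in general position.

Each edge of a cycle produces one crossing with the singular graph. Each vertex
of a cycle produces one arc across a 2-cell. A 2-cell receives at most two
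arcs, one from each end of its dual edge, and we may take these to cross at
most once. We thus create at most $16mN+8mN$ new true vertices.

The complement now consists of open balls. We merge these by puncturing 2-cells
that separate different balls. The result is an almost simple spine of $M$
with no further true vertices. \qed

\subsection*{Proof of Lemma~\ref{lem:two}}

Put $s=\sqrt{-3}$. We have $R_a(z)=a+1/(2(\bar z-\bar a))$, and so $R_0R_a$ is
represented by the determinant one matrix $I-E_a$, where
\[ E_a=\begin{pmatrix}0&a\\-2\bar a&2|a|^2\end{pmatrix}. \]
For our four values of $a$, the trace of $I-E_a$ is $-6$ or $-4$.

Write an invariant tiling as the image of the tiling in (H3) under some
$A\in\mathrm{GL}_2(\C)$. It is determined by the $\Lambda$-module
$\Pi=A\Lambda^2$, which we are free to rescale. Invariance means that
$A^{-1}(I-E_a)A=\mu B$ with $\mu\in\C$ and $B\in\mathrm{GL}_2(\Lambda)$. Taking
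traces shows that $\mu\in\mathbb{Q}(\omega)$, and taking determinants then shows
that $\mu$ is a unit of $\Lambda$. Hence $\Pi$ is preserved by the
$\Lambda$-algebra generated by $I$ and the $E_a$.

Let $e_{11},\dots,e_{22}$ be the matrix units. This algebra contains
$E_2+E_{-2}=16e_{22}$ and $E_s+E_{-s}=12e_{22}$, and hence $4e_{22}$ and
$4e_{11}$. Multiplying $E_a$ on both sides by these gives $16a\,e_{12}$ and
$32\bar a\,e_{21}$. Since $2$ and $s$ are coprime, the algebra contains
$32M_2(\Lambda)$.

Let $J\subset\C$ be the $\Lambda$-module generated by the coordinates of
elements of $\Pi$. Then $32(J\oplus J)\subseteq\Pi\subseteq J\oplus J$. So $J$
has rank one, and since $\Lambda$ is a principal ideal domain we may rescale to
make $J=\Lambda$. Now $2$ is prime in $\Lambda$ and
$\Pi\not\subseteq2\Lambda^2$. The Smith normal form therefore gives
$\Lambda^2/\Pi\cong\Lambda/2^j\Lambda$ for some $j\ge0$.

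The matrix $E_s$ acts on this cyclic module as a scalar, which must be a root
modulo $2^j$ of its characteristic polynomial $t^2-6t+6$. There is no root
modulo $4$, and so $j\le1$. If $j=0$ then $\Pi=\Lambda^2$. If $j=1$ then
$\Pi/2\Lambda^2$ is the unique line invariant under $E_s\equiv s\,e_{12}$
modulo $2$, and so $\Pi=\Lambda\oplus2\Lambda$.

There are thus at most two invariant tilings. Each $R_a$ exchanges the two
subdivisions of the tiling by cubes, and so both of these are invariant. \qed

\subsection*{Proof of Lemma~\ref{lem:rigid}}

Choose $\rho\ge1$ so that a regular ideal tetrahedron has volume less than
$\varepsilon/22$ outside the ball of radius $\rho-\frac12$ about its incentre.
We will choose an integer $k\ge16$ depending only on $\varepsilon$, and take
$m\ge k$. Constants in $O(\cdot)$ depend only on $k$.

\paragraph{Good tetrahedra.}
Lift $\tri$ to $\Hy$. Straightening gives a $\pi_1(M)$-equivariant map
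$f\colon\Hy\to\Hy$, which descends to a map of $M$ of degree one. By the
incentre of a lifted tetrahedron $\Delta$ we mean that of $f(\Delta)$. Let
$p(\Delta)$ be the volume of the set of points in $f(\Delta)$ that have only
one preimage under $f$.

Every point of $M$ has at least one preimage, and the integral of the number of
preimages is at most $|\tri|v_3=\vol M+Dv_3$. The points with several preimages
therefore have volume at most $Dv_3$, and
\[ \sum_{\Delta\in\tri}\bigl(v_3-p(\Delta)\bigr)\le2Dv_3 . \]
Call $\Delta$ \emph{good} if $p(\Delta)>v_3-1/k$, and \emph{perfect} if all
tetrahedra within distance $k$ of it in the dual graph are good. All but $O(D)$
tetrahedra of $\tri$ are good. Since the dual graph is 4-valent, all but $O(D)$
are perfect. The map $f$ preserves orientation on good tetrahedra, because it
has degree one. Moreover:
\begin{equation}\label{eq:overlap}
\text{if $\Delta,\Delta'$ are good lifts and
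$\vol(f(\Delta)\cap f(\Delta'))\ge1/k$, then $\Delta=\Delta'$.}
\end{equation}

\paragraph{Models.}
Call a triangle of $L_v$ \emph{remote} if it has distance at least $k$ from
every port. All but $O(qN)$ triangles are remote. A remote triangle determines
a point of $M$ at which the eight copies $P_{v,g}$ meet. We call the lifts of
these points \emph{sites}. As $m\to\infty$, the vertices of the tessellation by
copies of $\widetilde P_m$ converge to the centres of the cubes. Adjacent
centres are at distance $2\operatorname{artanh}(1/\sqrt3)\approx1.32$, and no
two centres are nearer than this. So for large $k$, distinct sites are more than
distance $1$ apart, and sites joined by an edge of the tessellation are less
than $2$ apart.

Three perpendicular face planes pass through a site $x$. They are the
mid-planes of a unique regular ideal cube, whose vertices inherit labels $g$
from the eight octants at $x$. Each state cuts this cube into five \emph{model}
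tetrahedra. Using the labels, we identify the models with the lifted tetrahedra
of the corresponding cube of $X$. This identification preserves orientation,
since it matches the octants at $x$.

Say that a lifted tetrahedron $\Delta$ is \emph{close} to a model $\tau$ if, in
the ball model centred at the incentre of $\tau$, the vertices of $f(\Delta)$
match those of $\tau$ to within Euclidean distance $\delta$. We fix a universal
$\delta$ so small that:
\begin{itemize}
\item the matching of vertices is unique and preserves orientation;
\item the ball of radius $\frac14$ about the incentre of $\tau$ lies in
$f(\Delta)$ and contains its incentre;
\item no tetrahedron is close to both central models at a site.
\end{itemize}
This ball has volume greater than $\frac1{16}$. By \eqref{eq:overlap}, at most
one good tetrahedron is close to a given model $\tau$; we call it
$\varphi(\tau)$ when it exists. For the same reason, $\varphi$ is defined on at
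most one of the two central models at a site.

\begin{claim}
The following holds for all sufficiently large $k$. Suppose a site $x$ lies
within $\rho$ of the incentre of a perfect tetrahedron. Then there is a state
such that $\varphi$ is defined on all models of that state at all sites within
distance $3$ of $x$. On these models, $\varphi$ is injective and respects the
face gluings of $X$.
\end{claim}

\begin{proof}
Otherwise take counterexamples with $k\to\infty$, with sites $x_k$ and perfect
tetrahedra $\Delta_k$. We pass to subsequences freely. Normalise so that $x_k$
is a vertex of face $0$ of $\widetilde P_m$, in the coordinates where
$\widetilde P_m\to\widetilde P_\infty$. The port faces then leave every compact
set. The models near $x_k$ converge to tiles of the two subdivisions in
Lemma~\ref{lem:two}, with one subdivision for each state.

The incentres of the $\Delta_k$ are bounded, and so by (H1) the $f(\Delta_k)$
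converge to a regular ideal tetrahedron $\tau_0$. Let $\mathcal S$ be the
regular tiling that contains $\tau_0$.

Consider the neighbour of $\Delta_k$ across a given face. It is good, and three
of its vertices converge to distinct ideal points. The isometries in (H1) are
therefore bounded, and any limit of its straightening is regular and ideal.
Since both tetrahedra are positively oriented, this limit is the neighbour of
$\tau_0$ in $\mathcal S$. Repeating this along a path in the dual graph, we
obtain for each tile $\tau\in\mathcal S$ tetrahedra $\Delta_k(\tau)$, good for
large $k$, whose straightenings converge to $\tau$.

Distinct tiles give distinct tetrahedra for large $k$. If $\tau$ and $\tau'$
are adjacent, then $\Delta_k(\tau')$ and the appropriate neighbour of
$\Delta_k(\tau)$ both converge to $\tau'$. By \eqref{eq:overlap} they are
eventually equal, and so face gluings are respected.

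Now let $a\in\{\pm2,\pm\sqrt{-3}\}$. Faces $0$ and $a$ have the same colour and
are not ports. The product $\gamma_k$ of the reflections in these two faces of
$\widetilde P_m$ is therefore a deck transformation of $M$, and
$\gamma_k\to R_0R_a$. The tetrahedra $\gamma_k\Delta_k$ are good, and their
straightenings converge to $R_0R_a\tau_0$. This limit meets some
$\tau\in\mathcal S$ in positive volume. By \eqref{eq:overlap} we eventually
have $\gamma_k\Delta_k=\Delta_k(\tau)$, and so $R_0R_a\tau_0=\tau$. Hence
$R_0R_a$ preserves $\mathcal S$.

By Lemma~\ref{lem:two}, $\mathcal S$ is one of the two subdivisions. The claim
concerns only a bounded number of models, and so it holds for large $k$ with
the corresponding state. This is a contradiction.
\end{proof}

Fix $k$ as in the claim. By (H1) we may also assume that every good tetrahedron
has straightened volume less than $\varepsilon/22$ outside the ball of radius
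$\rho-\frac12$ about its incentre. Declare a triangle \emph{clean} if it is
remote and its sites satisfy the hypothesis of the claim.

\paragraph{Proof of (iii).}
The claim gives each clean triangle a unique state, and adjacent clean
triangles have the same state. The map $\varphi$ is defined on all the
corresponding models, is equivariant, and respects face gluings.

The incentre of a model is within $\log2$ of its site. So if
$\varphi(\tau)=\varphi(\tau')$, then the two sites are within
$2(\log2+\frac14)<3$ of each other, and the claim gives $\tau=\tau'$. Thus
$\varphi$ descends to a simplicial map on $X_K$ that preserves orientation and
is injective on tetrahedra. Every open face and open edge in $X_K$ has all of
its incident tetrahedra in the domain of $\varphi$, and these map bijectively
to the tetrahedra incident with its image. Hence $\varphi$ is an embedding.

Both $\varphi$ and the inclusion lift to equivariant maps from the preimage of
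$X_K$ to $\Hy$. The geodesic homotopy between these lifts descends to $M$.

\paragraph{Proof of (i).}
The balls of radius $\frac12$ about the sites are disjoint, and each has volume
greater than $\frac12$. For an unclean remote triangle, this ball is covered by
straightenings of imperfect tetrahedra, and by parts of perfect ones that lie
more than $\rho-\frac12$ from their incentres. The number of such triangles is
therefore at most $2\bigl(O(D)+11m^2N\cdot\varepsilon/22\bigr)$. There are
$O(qN)$ other unclean triangles.

\paragraph{Proof of (ii).}
Suppose an unclean remote triangle is adjacent to a clean one. By the claim,
some good tetrahedron is close to one of its central models. The incentre of
this tetrahedron is within $\frac14$ of the site, and so the tetrahedron is not
perfect. Different triangles give different tetrahedra of $\tri$, and so there
are $O(D)$ such triangles. The triangles that are not remote contribute $O(qN)$
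further edges. \qed

\subsection*{Proof of Lemma~\ref{lem:isotopy}}

For a ring $Z\subset L_v$, let $S(Z)$ be the corresponding end of the boundary
of a truncated neck. It consists of one disc in each $P_{v,g}$, whose boundary
runs through the faces indexed by $Z$. It is two-sided, and it is connected
because all four colours occur on $Z$.

Let $W_Z$ be the right-angled Coxeter group with a generator for each vertex of
$Z$, in which consecutive generators commute. A generic loop in $M$ spells a
word in $W_Z$ as it crosses the faces of the $P_{v,g}$ indexed by $Z$. Two such
faces share an edge only when they are consecutive on $Z$, and so this defines
a homomorphism $\theta_Z\colon\pi_1(M)\to W_Z$.

The surface $S(Z)$ is an eightfold cover of the mirrored polygon whose orbifold
group is $W_Z$, and the composite $\pi_1(S(Z))\to\pi_1(M)\to W_Z$ is induced by
this cover. The composite is therefore injective, and $S(Z)$ is incompressible.
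On the other hand, $\theta_Z$ kills $\pi_1(S(Z'))$ for any ring $Z'$ disjoint
from $Z$. So:
\begin{equation}\label{eq:conj}
\text{no non-trivial element of $\pi_1(S(Z'))$ is conjugate into
$\pi_1(S(Z))$.}
\end{equation}
In particular, no two components of $F$ are parallel.

Next we show that $\pi_1(S)$ is its own normaliser, for each component $S=S(Z)$
of $F$. If not, then $S$ has two disjoint closed lifts to the cover of $M$
corresponding to $\pi_1(S)$, and both are homotopy equivalences. These lifts
bound a compact region. Hence some component of $M$ cut along $S$ has a finite
cover inside this region, and every loop in that component has a power
conjugate into $\pi_1(S)$. But the surfaces for the rings of radius one less
and one more than $Z$ can be placed on the two sides of $S$, by moving their
caps slightly. This contradicts \eqref{eq:conj}.

Now let $\psi\colon F\to M$ be the given embedding. We correct it one component
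$S$ at a time. By Waldhausen \cite[Proposition~5.4 and
Corollary~5.5]{waldhausen68}, homotopic two-sided incompressible surfaces in an
irreducible manifold are isotopic, through a sequence of pushes across product
regions bounded by parts of the two surfaces. Apply this to $\psi(S)$ and $S$.
A component that has already been corrected is disjoint from both surfaces. It
cannot lie in a product region, since it is closed, incompressible and not
parallel to $S$. So the ambient isotopy can be chosen to fix all such
components.

After this isotopy, $\psi$ restricts to a homeomorphism of $S$ that is homotopic
to the identity in $M$. It acts on $\pi_1(S)$ as conjugation by an element of
the normaliser, and hence as an inner automorphism. It is therefore isotopic to
the identity in $S$, and we correct it in a collar of $S$. \qed

\subsection*{Proof of Theorem~\ref{thm:estimate}}

Put $\varepsilon=\eta/(100w)$ and take $C$ from Lemma~\ref{lem:rigid}. We choose
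$r\ge\max(4,i_0)$ large in terms of $\varepsilon$, $C$ and $w$, and then $m$
large in terms of $r$ and $\eta$. Neither choice depends on $G$. The upper bound
follows from Theorem~\ref{thm:upper} once $24m\le\eta q$.

For the lower bound, let $\tri$ be a minimal triangulation of $M$, with defect
$D$. Since $\unc(G)\le2N$, Lemma~\ref{lem:manifold} and Theorem~\ref{thm:upper}
give $|\tri|\le11m^2N$ and $D\le(2w+1)qN$. Apply Lemma~\ref{lem:rigid}, and write
$C'=(2w+2)C$, so that $C(D+qN)\le C'qN$.

\paragraph{Step 1: most blocks are almost clean.}
There are $qN$ blocks in all the tori $L_v$, each with $512r^2$ triangles. Call
a block \emph{sound} if it contains at most $r/10$ unclean triangles, and let
$\beta$ be the number of unsound blocks. By Lemma~\ref{lem:rigid}(i), at most
$\varepsilon qN+C'qN/(256r^2)$ blocks are more than half unclean.

Suppose a block has $U\le256r^2$ unclean triangles. Then at least
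$\frac12\sqrt U$ of its interior edges separate clean from unclean triangles.
To see this, view the block as a $16r\times16r$ array of rhombi. After possibly
exchanging rows and columns, at least $\sqrt{U/2}$ rows contain an unclean
triangle. If no row is entirely unclean, then each of these rows contains a
separating edge. Otherwise every column contains an unclean triangle, at most
$8r$ columns are entirely unclean, and the others provide at least
$8r\ge\frac12\sqrt U$ separating edges.

By Lemma~\ref{lem:rigid}(ii), there are thus at most $2C'qN/\sqrt{r/10}$ further
unsound blocks. For large $r$ we obtain
\[ \beta\le2\varepsilon qN . \]

\paragraph{Step 2: rings and networks.}
Call a neck \emph{enclosed} if the blocks at both of its ends are sound. An
unclean triangle meets at most two rings about a given port. So for each
enclosed neck we can choose a radius $i\in[r,2r]$ for which both rings lie in
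$K$.

Likewise, an unclean triangle meets only two lattice lines parallel to each
side of a block. In each sound block, take all the lattice segments in these two
directions that cross its interior and meet none of its unclean triangles.
Their interiors form a connected subset of $K$ that meets every chosen ring in
the block. This gives the block a state, shared by all of its chosen rings. If
two sound blocks share a side, then some segment of one continues within $K$ to
a segment of the other.

The sound blocks form at most $N+4\beta$ connected clusters, since a cluster
either fills a torus or borders an unsound block. For each cluster, its segments
and chosen rings form a connected subset of $K$. This remains connected when we
delete the open hexagons inside the chosen rings, since a path can go around a
ring instead. We call the result a \emph{network}.

\paragraph{Step 3: finding the necks in $\tri$.}
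Let $F$ be the union of the boundaries of the truncated enclosed necks, with the
chosen radii. Take a small ball about each vertex of $\tri$, and arrange that
$\varphi$ matches the truncation of $X$ with the truncation of $\tri$ by these
balls. Then $\varphi$ embeds $F$ minus its caps as a union of truncated faces of
$\tri$. The boundary circles lie on the vertex-linking spheres, and we fill them
with disjoint discs inside the balls. Since $\pi_2(M)=0$, the resulting
embedding of $F$ is homotopic to the inclusion.

By Lemma~\ref{lem:isotopy}, this embedding extends to an orientation-preserving
homeomorphism $\Phi$ of $M$. The images under $\Phi$ of the truncated necks are
disjoint, and each is a union of truncated tetrahedra and pieces of balls. As
$\varphi$ also preserves orientation, $\Phi$ and $\varphi$ agree on which side
of the surface is the inside.

The boundary circles cut the vertex-linking spheres into regions. Call a region
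\emph{inner} if it lies in the image of a truncated neck, and \emph{outer}
otherwise. Form a graph with a node for each region and an edge for each circle.
This graph is a forest, because the links are spheres, and every edge joins an
inner node to an outer node.

Fix a network in $L_v$ and a label $g$. Take a thin neighbourhood of the network
in $K$, remove the closed hexagons, and place the result in the horotorus of the
cusp $(v,g)$. This set is connected, and its image under $\varphi$ avoids all
the circles. The circles belonging to this network and this label therefore
border a single outer region. Hence at most $8(N+4\beta)$ outer nodes have
positive degree. Counting edges in the forest, at most $8(N+4\beta)$ inner nodes
have degree two or more.

Call an enclosed neck \emph{intact} if all of its inner regions are discs or
whole spheres. We have shown that all but $8N+32\beta$ enclosed necks are
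intact. For an intact neck of radius $i$, glue together the tetrahedra in its
image along their common faces. The vertex links of this complex are the inner
regions. Each disc region bounds a ball together with its cap, and replacing
this ball by the cone on the region does not change the manifold. Through
$\Phi$, the complex is therefore a triangulation of $\neck_i$ that extends the
boundary triangulation given by the two states. If these states are equal, then
it has at least $\nu_i\ge60i^2+w$ tetrahedra.

\paragraph{Step 4: plugging the necks.}
Let $\ell$ be the number of intact necks whose ends are in equal states. For
each of the $q$ block positions, the sound blocks in that position assign states
to some vertices of $G$. Extend this assignment arbitrarily. At least $\unc(G)$
edges then have equal states at their ends. Each unsound block affects at most
four necks, and so
\[ \ell\ge q\unc(G)-4\beta-(8N+32\beta)\ge q\unc(G)-72\varepsilon qN-8N . \]

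Let $M'$ be the manifold obtained from our construction by omitting these $\ell$
necks. Remove the tetrahedra of each such neck from $\tri$. To each of the two
exposed surfaces attach a \emph{plug}, consisting of the $6i^2$ cubes that lie
above the hexagon when its port is glued as an ordinary face, subdivided in the
state of the block. The two plugs have $60i^2$ tetrahedra in total.

In the vertex links this operation replaces discs by discs, and so the result is
a triangulation $\tri'$ of a closed manifold. On the complement of the removed
necks, $\Phi^{-1}$ is a homeomorphism that respects the attaching maps of the
plugs. This manifold is therefore $M'$. By Lemma~\ref{lem:manifold} and (H2),
\[ \vol(M)/v_3=\vol(M')/v_3\le|\tri'|\le|\tri|-w\ell . \]
It follows that
\[
c(M)=|\tri|\ge10m^2N+wq\unc(G)-\bigl(0.72\,\eta q+8w+o(m^2)\bigr)N .
\]
For fixed $r$, the number $q$ is a constant multiple of $m^2$. The bracket is
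therefore at most $\eta q$ once $m$ is large. \qed

\end{document}
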